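\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\wh}{\widehat}
\newcommand{\tO}{\tilde{O}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Err}{\mathsf{Err}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\title{Learning Fourier-Sparse Signals to High Accuracy\\ in Nearly Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
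We study how to learn a signal $x(t)=\sum_{j=1}^k\alpha_je^{2\pi\bi f_jt}$, with arbitrary real frequencies in $[-F,F]$, from samples of $x+\eta$ on $[-1,1]$. Cai, Chen, Shao, and Wang (2026) reach $L_2$ error $O(\|\eta\|)+\delta\|x\|$ with $\tO(k/\delta^4)$ samples and time. Earlier algorithms depend polylogarithmically on $1/\delta$, but take $\tO(k^4)$ samples.

We give an algorithm with error $(1+\epsilon)\|\eta\|+\delta\|x\|$ whose sample complexity and running time are $\frac k\epsilon\log^{O(1)}\frac{kF}{\epsilon\delta}$. Its output is a Fourier-sparse signal whose number of frequencies obeys the same bound. The sample complexity is optimal up to the logarithmic factor. We also show that the optimal length of a set covering the frequencies of $x$, up to a $\gamma$ fraction of its energy, is $\tilde\Theta(k^2\min\{k,1/\gamma\})$, and we find such a set in time $\tO(k)$. Finally, we prove that high-accuracy learning with exactly $k$ output frequencies is NP-hard.
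\end{abstract}

\section{Introduction}
A signal is \emph{$k$-Fourier-sparse} if it has the form $x(t)=\sum_{j=1}^k\alpha_je^{2\pi\bi f_jt}$ with $\alpha_j\in\C$ and $f_j\in\R$. A learner knows $k$ and a bound $F\ge1$ on the $|f_j|$. It may query $y=x+\eta$ at points of the window $[-1,1]$, where $\eta$ is an arbitrary square-integrable function fixed in advance. We write $\|\cdot\|$ for the $L_2$ norm on the window.

When the frequencies are not separated, even exponentially small noise can hide them \cite{Moi15}. Chen, Kane, Price, and Song \cite{CKPS16} showed that the signal can still be learned. They find $\tilde x$ with
\begin{equation}\label{eq:goal}
\|\tilde x-x\|\le C\|\eta\|+\delta\|x\|
\end{equation}
for a constant $C$, in time $\poly(k,\log F,\log\frac1\delta)$. The logarithmic dependence on $\delta$ makes the second term essentially free, so the error follows the noise however small it is. Later work lowered $C$ to $3+\sqrt2+\epsilon$ \cite{GSSWZ22} and the number of samples to $\tO(k^4)$ \cite{SSWZ23}.\footnote{$\tO$ and $\tilde\Theta$ hide fixed powers of $\log\frac{kF}{\epsilon\delta}$, or of $\log\frac{kF}{\gamma}$ in statements about covers.}

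For constant $\delta$, the sample complexity then fell to $\tO(k^3)$ \cite{CCSW26a,Zha26}, and recently Cai, Chen, Shao, and Wang \cite{CCSW26b} obtained $\tO(k)$ samples and time. In the notation of \eqref{eq:goal}, their Theorem 5.1 needs $\tO(k/\delta^4)$ samples. They also cover the frequencies of $x$ with an error that is optimal at constant accuracy.

\begin{question}\label{q1}
Can nearly linear time be combined with a polylogarithmic dependence on $1/\delta$? What are the best ratio $C$ and the best covering error at high accuracy?
\end{question}

The output of \cite{CCSW26b} is sparse in a Haar--Fourier basis, but it may have about $k^2$ frequencies. Their algorithm that outputs $k$ frequencies takes time $\tO(k)^{O(k)}$. Liu, Li, and Moitra \cite{LLM22} output $\tO(k)$ frequencies in polynomial time. Their error has a polylogarithmic ratio, is measured on a smaller window, and is relative to $\sum_j|\alpha_j|$, which can be arbitrarily larger than $\|x\|$.

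\begin{question}\label{q2}
How few frequencies can an efficient learner output while guaranteeing \eqref{eq:goal}?
\end{question}

\subsection{Main Results}
\paragraph{Reconstruction.} Our main theorem addresses both questions. As in earlier work, time counts arithmetic operations on complex numbers (see Section~\ref{sec:prelim}).

\begin{theorem}\label{thm:main}
Let $\epsilon,\delta\in(0,1/2]$. There is an algorithm that takes $\tO(k/\epsilon)$ nonadaptive samples of $y=x+\eta$, runs in time $\tO(k/\epsilon)$, and outputs an $\tO(k/\epsilon)$-Fourier-sparse signal $\tilde x$ such that, with probability $0.99$,
\[
\|\tilde x-x\|\le(1+\epsilon)\|\eta\|+\delta\|x\| .
\]
The frequencies of $\tilde x$ are real and have absolute value at most $(kF/\epsilon\delta)^{O(1)}$.
\end{theorem}

Nothing is assumed about the noise level, the amplitudes, or the gaps. The ratio cannot go below $1$, since $y=0$ is equally far from $x$ and $-x$. The factor $k/\epsilon$ is also necessary.

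\begin{theorem}\label{thm:samples}
Let $\delta\le\epsilon\le1/80$ and $F\ge k^2/\epsilon$. Any algorithm that achieves the error of Theorem~\ref{thm:main} with probability $0.9$ takes $\Omega(\frac k\epsilon\log\frac{\epsilon F}{k^2})$ samples, even if it is adaptive and may output any function.
\end{theorem}

\begin{table}[h]
\centering
\begin{tabular}{|l|c|c|c|c|}\hline
& samples & time & ratio $C$ & output frequencies\\\hline
\cite{CKPS16} & $\tO(k^{O(1)})$ & $\tO(k^{O(1)})$ & $O(1)$ & $\tO(k^{O(1)})$\\
\cite{GSSWZ22} & $\tO((k/\epsilon)^{O(1)})$ & $\tO((k/\epsilon)^{O(1)})$ & $3+\sqrt2+\epsilon$ & $\tO((k/\epsilon)^{O(1)})$\\
\cite{SSWZ23} & $\tO(k^4)$ & $\tO(k^{4\omega})$ & $O(1)$ & $\tO(k^4)$\\
\cite{CCSW26b} & $\tO(k/\delta^4)$ & $\tO(k/\delta^4)$ & $O(1)$ & $\tO(k^2/\delta^2)$\\
Theorem~\ref{thm:main} & $\tO(k/\epsilon)$ & $\tO(k/\epsilon)$ & $1+\epsilon$ & $\tO(k/\epsilon)$\\\hline
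\end{tabular}
\caption{Algorithms achieving \eqref{eq:goal}; $\omega$ is the matrix multiplication exponent.}
\end{table}

\paragraph{Frequency recovery.} Call $J\subset\R$ a \emph{$(C,\gamma)$-cover} of $x$ if there is a set $S$ of indices with $f_j\in J$ for all $j\in S$ and
\[
\Big\|\sum_{j\notin S}\alpha_je^{2\pi\bi f_jt}\Big\|^2\le C\|\eta\|^2+\gamma\|x\|^2 .
\]
Theorem 8.1 of \cite{CCSW26b} finds such a cover, with $C=O(1)$ and length $\tO(k^2/\gamma^2)$, in time $\tO(k/\gamma^2)$.

\begin{theorem}\label{thm:cover}
\begin{enumerate}
\item For $\gamma\in(0,1/2]$, there is an algorithm that uses $\tO(k)$ samples and time and, with probability $0.99$, outputs an $(O(1),\gamma)$-cover made of $\tO(k)$ intervals of total length $\tO(k^2\min\{k,1/\gamma\})$.
\item Fix $C$, and let $k$ be large enough, $F\ge k^5$, and $\gamma\le10^{-3}$. If an algorithm outputs a $(C,\gamma)$-cover $J$ with probability $0.9$, then $\E|J|=\Omega(k^2\min\{k,1/\gamma\}/\log^2k)$ on some observation, however many samples it takes.
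\end{enumerate}
\end{theorem}

So the optimal covering error of a list of $\tO(k)$ frequencies is $\tilde\Theta(k\min\{k,1/\gamma\})$.

\paragraph{Proper learning.} One would like Theorem~\ref{thm:main} with exactly $k$ output frequencies. This is NP-hard, even with an exponentially large ratio.

\begin{theorem}\label{thm:hard}
Given $k$, a rational $\sigma>0$, and a polynomial $y$ with coefficients in $\mathbb Q[\bi]$, it is NP-hard to distinguish the following cases.
\begin{itemize}
\item Some $k$-Fourier-sparse $x$ with frequencies in $[-1,1]$ has $\|x-y\|\le\sigma$.
\item Every $k$-Fourier-sparse $x$ has $\|x-y\|>2^k\sigma$.
\end{itemize}
Hence, unless $\mathrm{NP}=\mathrm{RP}$, no randomized Turing machine running in time $\poly(k,\log\frac1\delta)$ outputs a $k$-Fourier-sparse $\tilde x$ satisfying \eqref{eq:goal} with $C=2^{k-2}$, even for $F=1$.
\end{theorem}

Three limitations should be noted. The logarithmic factors are large and not optimized. We do not bound the bit complexity of Theorem~\ref{thm:main}, whose output may have exponentially large amplitudes. The hard instances have exponentially small noise, so proper learning in polynomial time at a constant noise level remains open.

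\paragraph{Organization.} Section~\ref{sec:prelim} fixes notation and Section~\ref{sec:overview} outlines the proofs. Sections~\ref{sec:structure} and~\ref{sec:frame} contain the structural results. Sections~\ref{sec:improper} and~\ref{sec:proper} prove Theorem~\ref{thm:main}, Section~\ref{sec:cover} proves Theorem~\ref{thm:cover}, and Section~\ref{sec:lower} proves Theorems~\ref{thm:samples} and~\ref{thm:hard}. Appendix~\ref{sec:related} records the origins of the tools we use.

\section{Preliminaries}\label{sec:prelim}
Until Section~\ref{sec:lower}, we move the window to $s\in[0,2]$ and use angular frequencies: $x(s)=\sum_j\alpha_je^{\bi\lambda_js}$. Signals on the window are extended by zero, so $\|\cdot\|$ is the norm of $L_2(0,\infty)$. For sequences, $\|\cdot\|$ is the $\ell_2$ norm. We may assume $\epsilon\le1/100$, and it suffices to reach the ratio $1+O(\epsilon)$. Put
\[
n:=\Big\lceil C_0\log\frac{kF}{\epsilon\delta}\Big\rceil
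\]
for a large constant $C_0$. Constants hidden in $O(\cdot)$ and $\Omega(\cdot)$ do not depend on $C_0$. Thus $e^{-\Omega(n)}$ absorbs factors $(nk/\epsilon)^{O(1)}$ and is smaller than $\epsilon$ and $\delta$.

\paragraph{Damped exponentials.} Let $\C_+$ be the open upper half-plane. For $z\in\C_+$, let $e_z(s):=e^{\bi zs}$, and let $\phi_z:=\sqrt{2\Im z}\,e_z$ be its normalization. For a finite multiset $Z\subset\C_+$, let $V_Z$ be the span of the functions $s^re_z$ with $z\in Z$ and $r$ less than the multiplicity of $z$. Let $P_Z$ be the orthogonal projection onto $V_Z$. Unions of multisets add multiplicities. The \emph{cost} of a point and of a multiset is
\[
\kappa(z):=\max\{1,\sqrt{\Im z}\},\qquad\kappa(Z):=\sum_{z\in Z}\kappa(z).
\]
We call $Z$ \emph{tame} if $|Z|\le(nk/\epsilon)^{O(1)}$ and $e^{-O(n)}\le\Im z\le|z|\le e^{O(n)}$ for all $z\in Z$. The constants here increase only a bounded number of times in the proof, and the algorithm knows them.

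For $u\in L_2(0,\infty)$, the transform $\wh u(z):=\int_0^\infty u(s)e^{-\bi zs}ds$ is analytic in the lower half-plane. We have $u\in V_Z$ exactly when $\wh u=A/D_Z$, where $D_Z(z):=\prod_{\zeta\in Z}(z-\zeta)$ and $\deg A<|Z|$. Also $\ip u{s^re_z}=\bi^r\wh u^{(r)}(\bar z)$.

Let $b_W:=D_W/D_{\overline W}$ be the Blaschke product of $W$. The function $1/b_W$ is unimodular on $\R$, and is bounded and analytic below $\R$ with zeros $\overline W$. So $\wh u\mapsto\wh u/b_W$ defines an isometry $M_W$ of $L_2(0,\infty)$ onto $V_W^\perp$. Let $T_W$ be its adjoint. Since $M_W$ preserves every $V_Z^\perp$, we get the following standard facts \cite{Nik02}.

\begin{fact}\label{fact:model}
$M_WT_W=I-P_W$, and $\|u\|^2=\|P_Wu\|^2+\|T_Wu\|^2$. Moreover $T_{W\cup W'}=T_WT_{W'}$, $T_WV_Z\subseteq V_Z$, and $M_WV_Z\subseteq V_{W\cup Z}$. If $\wh u=A/D_Z$, then $\wh{T_Wu}=A'/D_Z$ with $A'=AD_WD_{\overline W}^{-1}\bmod D_Z$.
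\end{fact}

\paragraph{Whitney squares.} These are the squares $Q=[a\ell,(a+1)\ell]\times[\ell,2\ell]\subset\C_+$ with $a\in\Z$ and $\ell\in2^\Z$. We write $\ell_Q$ for the side and $z_Q$ for the center. They tile $\C_+$, and squares that touch have sides within a factor of $2$.

\paragraph{Computation.} Arithmetic, comparisons, $\exp$, $\log$, and rounding of numbers of size $e^{O(n)}$ have unit cost. For polynomials of degree $d$, the following take $d\log^{O(1)}d$ operations \cite{GG13}: products, gcds, modular inverses, Taylor shifts, interpolation, and reduction modulo several polynomials of total degree $d$.

\begin{lemma}\label{lem:poly}
Let $|\arg a|\le\pi/4$ and $0<\gamma<1/2$. On $[0,2]$, the function $e^{-as}$ is within $\gamma$ of its Chebyshev interpolant of degree $O(\sqrt{1+|a|}\log\frac{1+|a|}\gamma)$.
\end{lemma}
\begin{proof}
Let $\sigma=(1+|a|)^{-1/2}$. On the ellipse $s=1-\cos(\varphi+\bi\sigma)$ we have $s=2(X+\bi Y)^2$ with $X,Y$ real and $|Y|\le\sigma$. Hence $\Re(as)\ge2\Re(a)(X^2-Y^2-2|XY|)\ge-4|a|Y^2\ge-4$. So the interpolation error in degree $d$ is $O(e^{-\sigma d}/\sigma)$ \cite[Theorem 8.2]{Tre13}.
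\end{proof}

\section{Overview}\label{sec:overview}
\paragraph{The cost of a boundary layer.} Clustered frequencies can concentrate energy near an end of the window. By Lemma~\ref{lem:poly}, a layer $e^{\bi\xi s-hs}$ can be built from $\tO(\sqrt h)$ real frequencies, which is the reason for the cost $\kappa$. Section~\ref{sec:structure} proves a converse. After we cut off one end of the window, every $k$-Fourier-sparse signal is exponentially close to an element of some $V_Z$ with $\kappa(Z)=\tO(k)$. The proof writes $x$ as an integral over a contour that stays away from the frequencies.

\paragraph{Sampling.} Elements of $V_Z$ are $\tO(|Z|)$-sparse, up to an exponentially small error, in a nearly tight frame of damped exponentials. This replaces the $\ell_1$ bound of \cite{CCSW26b}, whose polynomial tails cause the factor $\poly(1/\delta)$. A sparse Fourier transform at each scale, followed by soft thresholding, then gives the ratio $1+\epsilon$.

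\paragraph{Reducing the cost.} The resulting estimate has few terms, but they may be expensive: even one tone has coefficients at every scale. So we repeatedly select the frame vectors whose energy is large compared with their cost. Subtracting them would enlarge the class that contains the residual, and this loss would compound over $\log(1/\delta)$ rounds. We apply $T_W$ instead. It removes the selected energy and keeps the unknown signal in \emph{the same} space $V_Z$, so the costs of the rounds only add up.

\paragraph{Hardness.} Fitting $k$ tiny frequencies to a polynomial amounts to finding a real-rooted polynomial in a linear space. The pencil spanned by $(Y-1)^3$ and $(Y+1)^3$ has only two real-rooted members. We use one such pencil for each binary choice in an instance of Subset Sum.

\section{From Fourier-sparse Signals to Damped Exponentials}\label{sec:structure}
Let $\beta(s):=\Pr[\mathrm{Bin}(2n+1,s/2)\le n]$ and $w(s):=\sin(\frac\pi2\beta(s))$ on $[0,2]$. Since $\beta(s)+\beta(2-s)=1$, and by Hoeffding's inequality,
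\begin{equation}\label{eq:window}
w(s)^2+w(2-s)^2=1,\qquad 0\le w\le2e^{-n/4}\text{ on }[3/2,2].
\end{equation}
Truncating the sine series gives a polynomial $q$ of degree $O(n^2)$ with $|q-w|\le e^{-n}$ on $[0,2]$.

\begin{theorem}\label{thm:structure}
For every $k$-Fourier-sparse $x$ with bandlimit $F$, there are a tame $Z$ with $\kappa(Z)=O(n^6k)$ and $v\in V_Z$ such that $\|wx-v\|\le e^{-\Omega(n)}\|x\|$.
\end{theorem}

The proof uses two lemmas. Let $\Lambda:=\log_2(2k)$ and $R(z):=\sum_j\alpha_j/(z-\lambda_j)$.

\begin{lemma}\label{lem:resolvent}
If $h=\Im z\ge0$ and $\sqrt{1+h}\sum_j|z-\lambda_j|^{-1}\le1/(10\Lambda)$, then $|R(z)|=O(\|x\|)$.
\end{lemma}

\begin{lemma}\label{lem:fokas}
There is a set $\mathcal B$ of Whitney squares with $\ell_Q\ge1$, $|z_Q|\le e^{O(n)}$, and $\sum_{Q\in\mathcal B}\sqrt{\ell_Q}=O(k\Lambda^3)$ that has the following property. Let $D$ be the union of the tiles $Q-\bi$ for $Q\in\mathcal B$, and let $D^*$ be its reflection in $\R$. There are complex measures $\rho_+$ on $D$ and $\rho_-$ on $D^*$, of total variation $(2k)^{O(1)}\|x\|$, with
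\[
x(s)=\int e^{\bi zs}d\rho_+(z)+\int e^{\bi z(s-2)}d\rho_-(z)\qquad(0\le s\le2).
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Let $m=(2k)^{O(1)}\|x\|$ bound the sum of the two total variations. Discard the part of $\rho_-$ on tiles of side more than $2n$, and call the resulting function $x_1$. On these tiles $|e^{\bi z(s-2)}|\le e^{-n}$ for $s\le3/2$. So \eqref{eq:window} gives $w|x-x_1|\le e^{-\Omega(n)}m$ on $[0,2]$. Also $|x_1|\le m$ on $[0,2]$, and $|x_1(s)|\le e^{4ns}m$ for all $s\ge0$. Since $|e^{-2\bi z}|\le1$ on $D^*$, we can write $x_1=\int e^{\bi zs}d\rho$, where $\rho$ has total variation at most $m$.

On each remaining tile, with center $\zeta$ and side $\ell$, replace $e^{\bi zs}$ by $e^{\bi\zeta s}\sum_{r<20n}(\bi(z-\zeta)s)^r/r!$. Call the result $x_2$. As $\sum_{r\ge M}a^r/r!\le2^{-M}e^{2a}$ for $a\ge0$, the error is at most $2^{-20n}e^{(\sqrt2\ell-\Im\zeta)s}$. In $D$ we have $\Im\zeta=3\ell/2-1$, and in $D^*$ we have $\ell\le2n$. Hence $|x_1-x_2|\le2^{-20n}e^{6ns}m$ for all $s\ge0$.

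Let $N=Cn^2$ for a large integer constant $C$, and let $\theta(s):=\Pr[\mathrm{Poisson}(4Ns)<7N]$. This is $e^{-4Ns}$ times a polynomial of degree less than $7N$. Chernoff bounds give $1-\theta\le e^{-\Omega(N)}$ on $[0,3/2]$ and $\theta(s)\le e^{-Ns/32}$ for $s\ge2$. Chebyshev's growth inequality gives $|q(s)|\le2(2s)^{\deg q}$ for $s\ge2$. Therefore $|q\theta-w|\le e^{-\Omega(n)}$ on $[0,2]$, and $|q\theta|\le e^{-20ns}$ for $s\ge2$.

Take $v:=q\theta x_2$. The bounds above give $|v-wx|\le e^{-\Omega(n)}m$ on $[0,2]$ and $|v(s)|\le2e^{-14ns}m$ for $s\ge2$. Finally $v\in V_Z$, where $Z$ consists of the points $\zeta+4N\bi$ with multiplicity $O(n^2)$. So $\kappa(Z)=O(n^2)\sum_{Q\in\mathcal B}(\sqrt{\ell_Q}+n)=O(n^6k)$.
\end{proof}

\subsection{Proofs of Lemma~\ref{lem:resolvent} and Lemma~\ref{lem:fokas}}
\begin{proof}[Proof of Lemma~\ref{lem:resolvent}]
We build a filter of length at most $2$ that annihilates $x$ but not $e^{\bi zs}$. Let $H=\sqrt{1+h}$, $a=1-1/H$, and $N=\lceil H\ln2k\rceil\le2H\Lambda$, so that $a^N\le1/(2k)$. Define
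\[
p_0(u)=\frac12\Big(1-\frac{u-a}{1-au}\Big),\qquad p(u)=p_0(u)(1-a^Nu^N).
\]
Then $p$ is a polynomial of degree at most $N$ with $p(1)=0$, and $|p|\le1+\frac1{2k}$ on the closed unit disc. Let $\tau_j=\pi/\max\{h,|\Re z-\lambda_j|\}\le4.5/|z-\lambda_j|$. The hypothesis gives $H\sum\tau_j\le0.45$ and $N\sum\tau_j\le2$. So
\[
m(\xi):=\prod_jp\big(e^{\bi\tau_j(\xi-\lambda_j)}\big)=\sum_rc_re^{\bi\xi s_r}
\]
has all $s_r\in[0,2]$, vanishes at every $\lambda_j$, and satisfies $|m|\le2$ on $\overline{\C_+}$. Bernstein's inequality gives $|m'|\le4$ there.

Let $u_j=e^{\bi\tau_j(z-\lambda_j)}$. Either $u_j=-e^{-\tau_jh}$, or $\tau_jh=\pi$ and $|u_j|=e^{-\pi}$. In both cases
\[
|1-p_0(u_j)|=\frac{(1-a)|1+u_j|}{2|1-au_j|}\le\frac{\tau_jh}H\le\tau_jH .
\]
Hence $|m(z)|\ge(1-0.45)(1-\frac1{2k})^k\ge\frac14$.

For real $\xi$ we have $\frac{m(z)-m(\xi)}{z-\xi}=\int_0^2g(s)e^{\bi\xi s}ds$, where $g(s)=\bi\sum_{s_r\ge s}c_re^{\bi z(s_r-s)}$. The left side has modulus at most $4\min\{1,|z-\xi|^{-1}\}$, so $\|g\|=O(1)$ by Plancherel's identity. Setting $\xi=\lambda_j$ and summing with weights $\alpha_j$ gives $m(z)R(z)=\int_0^2gx$. Now apply Cauchy--Schwarz.
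\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:fokas}]
Let $\mathcal B$ consist of the squares with $\ell_Q\ge1$ and $\sum_j\sqrt{\ell_Q}/|z_Q-\lambda_j|\ge1/(50\Lambda)$. Fix the side $\ell$. Terms with $|z_Q-\lambda_j|>100k\Lambda\sqrt\ell$ contribute less than half of the threshold. So every $Q\in\mathcal B$ lies within this distance of a frequency, and $\ell\le(100k\Lambda)^2$. The other terms, summed over all squares of side $\ell$, total $O(k\Lambda/\sqrt\ell)$. Thus $\mathcal B$ has $O(k\Lambda^2/\sqrt\ell)$ squares of side $\ell$, and there are $O(\Lambda)$ possible sides.

The tiles $Q-\bi$ with $\ell_Q\ge1$ cover $\overline{\C_+}$. If $Q\notin\mathcal B$ and $z\in Q-\bi$, then $|z_Q-\lambda_j|\le3.5|z-\lambda_j|$. For $\ell_Q\ge2$ this holds because $\Im z\ge\ell_Q/2$, and for $\ell_Q=1$ because $|z_Q-\lambda_j|\ge50$. As $1+\Im z\le2\ell_Q$, Lemma~\ref{lem:resolvent} applies to $z$. In particular, every $\lambda_j$ is interior to $D\cup D^*$.

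Let $\Gamma_+$ and $\Gamma_-$ be the upper and lower parts of the positively oriented boundary of $D\cup D^*$. Put $R^\flat(z)=\sum_j\alpha_je^{2\bi\lambda_j}/(z-\lambda_j)$. Lemma~\ref{lem:resolvent} gives $|R|=O(\|x\|)$ on $\Gamma_+$. Applied to $\overline{x(2-s)}$, it gives $|R^\flat|=O(\|x\|)$ on $\Gamma_-$.

Let $X(z)=\int_0^2x(s)e^{-\bi zs}ds$. This function is entire, and direct integration shows $R=e^{-2\bi z}R^\flat+\bi X$. Substitute this on $\Gamma_-$ in the residue formula $x(s)=\frac1{2\pi\bi}\int_{\Gamma_+\cup\Gamma_-}R(z)e^{\bi zs}dz$, and move the integral of $X$ to the real axis:
\[
x(s)=\frac1{2\pi\bi}\int_{\Gamma_+}R(z)e^{\bi zs}dz+\frac1{2\pi}\int_{D\cap\R}X(\xi)e^{\bi\xi s}d\xi+\frac1{2\pi\bi}\int_{\Gamma_-}R^\flat(z)e^{\bi z(s-2)}dz .
\]
We have $|X|\le\sqrt2\|x\|$ on $\R$, and all three paths have length $(2k)^{O(1)}$.
\end{proof}

\section{A Frame for Damped Exponentials}\label{sec:frame}
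For $\nu=(j,m)\in\Z^2$, let $\ell_j=e^{j/n}$, $L_j=2\pi n/\ell_j$, and $z_\nu=\ell_j(m/n+\bi)$. Define
\[
g_j(s):=\Big(\frac{4^n}{n\,\Gamma(2n)}\Big)^{1/2}(\ell_js)^ne^{-\ell_js},\qquad\psi_\nu(s):=L_j^{-1/2}g_j(s)e^{2\pi\bi ms/L_j}.
\]
So $\psi_\nu$ is a multiple of $s^ne_{z_\nu}$. Write $Uu:=(\ip u{\psi_\nu})_\nu$.

\begin{theorem}\label{thm:frame}
We have $\|U^*U-I\|\le e^{-\Omega(n)}$. For every tame $Z$, one can list in time $\tO(|Z|)$ a set $S(Z)$ of $O(n^4|Z|)$ indices, whose points $z_\nu$ form a tame set, such that all $v\in V_Z$ satisfy
\begin{align}
\sum_{\nu\notin S(Z)}|\ip v{\psi_\nu}|&\le e^{-\Omega(n)}\|v\|,\label{eq:sparse}\\
\sum_\nu\sqrt{\kappa(z_\nu)}\,|\ip v{\psi_\nu}|&\le O(n^3)\sqrt{\kappa(Z)}\,\|v\|.\label{eq:weighted}
\end{align}
\end{theorem}

The points of $Z$ may be arbitrarily close to each other. The next lemma gives a stable representation regardless.

\begin{lemma}\label{lem:contour}
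For tame $Z$, one can list in time $\tO(|Z|)$ a set $\mathcal B$ of Whitney squares with tame centers, $|\mathcal B|=O(n|Z|)$, and $\sum_{Q\in\mathcal B}\kappa(z_Q)=O(n\kappa(Z))$, such that the following holds. Let $\Gamma$ be the boundary of their union. Every $v\in V_Z$ satisfies
\[
v=\frac1{2\pi}\int_\Gamma\wh v(z)e_z\,dz=:\int_\Gamma\phi_z\,d\rho(z),
\]
with $\int d|\rho|\le O(n)\sqrt{|Z|}\|v\|$ and $\int\sqrt\kappa\,d|\rho|\le O(n)\sqrt{\kappa(Z)}\|v\|$. For $Q\in\mathcal B$, the function $\wh v$ is analytic and $O(\|v\|/\sqrt{\ell_Q})$ within distance $\ell_Q/4$ of $\Gamma\cap Q$.
\end{lemma}
\begin{proof}
For $\zeta\in Z$, let $\pi_\zeta(Q)=\ell_Q\Im\zeta/|z_Q-\bar\zeta|^2$. Let $\pi'_\zeta(Q)$ be $0$ if $\pi_\zeta(Q)<1/(400|Z|)$, and otherwise $\pi_\zeta(Q)$ rounded up to a power of two. Put $Q$ in $\mathcal B$ if $\sum_\zeta\pi'_\zeta(Q)\ge1/400$. Since $Z$ is tame, such squares have $\ell_Q=e^{\pm O(n)}$ and $|z_Q|\le e^{O(n)}$.

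For a fixed side $\ell$ we have $\sum_Q\pi_\zeta(Q)\le5\Im\zeta/(\ell+\Im\zeta)$. So $\mathcal B$ has $O(\sum_\zeta\frac{\Im\zeta}{\ell+\Im\zeta})$ squares of this side. Their number is $O(|Z|)$ and their total cost is $O(\kappa(Z))$. To list them, note that each $\pi'_\zeta$ is a step function of the position of $Q$ with $O(n)$ jumps, and sort the jumps.

If $Q\notin\mathcal B$, then $\sum_\zeta\pi_\zeta(Q)\le1/200$. For $z$ within distance $\ell_Q/2$ of such a square, $|z_Q-\bar\zeta|\le3.5|z-\bar\zeta|$ and $\Im z\le5\ell_Q/2$. Hence
\[
1-|b_Z(z)|^2\le\sum_\zeta\frac{4\Im z\Im\zeta}{|z-\bar\zeta|^2}\le123\sum_\zeta\pi_\zeta(Q)\le\frac34 .
\]
So $\Gamma$ encloses $Z$, and the residue theorem gives the representation. Every point of $\Gamma$ lies in a square outside $\mathcal B$, so $|b_Z|\ge1/2$ within distance $\ell_Q/4$ of $\Gamma\cap Q$.

The function $G=b_Z\wh v$ has no poles in $\overline{\C_+}$ and vanishes at infinity. So it lies in the Hardy space of $\C_+$, and $\int|G|^2\le2\pi\|v\|^2$ on every horizontal line in $\C_+$. By the mean value inequality, $|G(z)|=O(\|v\|/\sqrt{\Im z})$, and $\sum_{\ell_Q=\ell}\ell\sup_Q|G|^2=O(\|v\|^2)$ for each $\ell$. The first bound gives the last claim. For the remaining claims, use $|\rho|(Q)=O(\sqrt{\ell_Q}\sup_Q|G|)$ and Cauchy--Schwarz over $\mathcal B$.
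\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:frame}]
Extend $g_j$ by zero to $s<0$. Parseval's identity on $[0,L_j]$ gives
\[
\sum_m|\ip u{\psi_{j,m}}|^2=\sum_{r\in\Z}\int g_j(s)g_j(s+rL_j)u(s)\overline{u(s+rL_j)}\,ds .
\]
For the terms with $r=0$, apply Poisson summation in $j$:
\[
\Big|\sum_jg_j(s)^2-1\Big|\le\sum_{p\ne0}\frac{|\Gamma(2n+2\pi\bi np)|}{\Gamma(2n)}\le\sum_{p\ne0}(1+\pi^2p^2/4)^{-n}=O(3^{-n}).
\]
The second step keeps $2n$ factors of $|\Gamma(a+\bi b)/\Gamma(a)|^2=\prod_{r\ge0}(1+b^2/(a+r)^2)^{-1}$.

The terms with $r\ne0$ total at most $\|u\|^2\sup_s\sum_j\sum_{r\ne0}g_j(s)g_j(s+rL_j)$. Stirling's formula gives
\begin{equation}\label{eq:gj}
g_j(s)\le\chi(\ell_js/n)^n,\qquad\chi(\theta):=\theta e^{1-\theta}\mathbf 1_{\theta>0}\le1 .
\end{equation}
For $r\ne0$ we have $\chi(\theta)\chi(\theta+2\pi r)\le\chi(2\pi)<1/25$. Also $\sum_r\chi(\theta+2\pi r)=O(1)$ and $\sum_j\chi(\ell_js/n)=O(n)$. So the supremum is $O(n25^{-n})$, which proves the first claim.

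Now let $h=\Im z$. Direct integration and $\binom{2n}n\ge4^n/(2\sqrt n)$ give
\[
|\ip{\phi_z}{\psi_\nu}|\le2\sqrt{h/\ell_j}\,\big(\ell_j/|z-\bar z_\nu|\big)^{n+1}.
\]
Since $|z-\bar z_\nu|^2=(\Re z-m\ell_j/n)^2+(\ell_j+h)^2$, it follows that
\begin{equation}\label{eq:scale}
\sum_m|\ip{\phi_z}{\psi_{j,m}}|\le10n\frac{\sqrt{h\ell_j}}{h+\ell_j}.
\end{equation}
The terms with $|z-\bar z_\nu|\ge2\ell_j$ total at most $2^{1-n}$ times the right side.

We have $\kappa(z_\nu)\le\kappa(z)\max\{1,\sqrt{\ell_j/h}\}$. So \eqref{eq:scale} gives $\sum_\nu\sqrt{\kappa(z_\nu)}|\ip{\phi_z}{\psi_\nu}|=O(n^2)\sqrt{\kappa(z)}$. Integrating against $|\rho|$ from Lemma~\ref{lem:contour} proves \eqref{eq:weighted}.

Let $S(Z)$ contain, for each $Q\in\mathcal B$, the $O(n^3)$ indices with $\ell_Q\le\ell_j\le e^n\ell_Q$ and $|\Re(z_\nu-z_Q)|\le3\ell_j$. If $z\in Q$ and $\nu\notin S(Z)$, then $\ell_j>e^n\ell_Q$ or $|z-\bar z_\nu|\ge2\ell_j$. Hence $\sum_{\nu\notin S(Z)}|\ip{\phi_z}{\psi_\nu}|\le e^{-\Omega(n)}$. Integrating against $|\rho|$ proves \eqref{eq:sparse}.
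\end{proof}

\section{Improper Learning}\label{sec:improper}
\begin{theorem}\label{thm:improper}
Suppose we can sample $u\in L_2(0,\infty)$. Let $v\in V_Z$ for an unknown tame $Z$ with $|Z|\le K$. With $\tO(K/\epsilon)$ nonadaptive samples and time, one can compute a tame $Z_0$ of size $\tO(K/\epsilon)$ and $u_0\in V_{Z_0}$ such that, with probability $1-e^{-\Omega(n)}$,
\[
\|u_0-v\|\le(1+O(\epsilon))\|u-v\|+e^{-\Omega(n)}\|v\|.
\]
\end{theorem}

We need a sparse Fourier transform with an $\ell_\infty/\ell_2$ guarantee for arbitrary $L_2$ functions, and a thresholding rule that does not know the noise level. Let $f\in L_2(\R/\Z)$ have Fourier coefficients $f_m$, and let $N\le e^{O(n)}$ and $B\le(nk/\epsilon)^{O(1)}$. Let $\Err^2$ be the minimum of $\sum_{m\notin T}|f_m|^2$ over sets $T\subset[-N,N]$ of at most $B$ integers. Put
\[
\mu:=\max\{\Err/\sqrt B,\ e^{-n}\|f\|\}.
\]

\begin{lemma}\label{lem:sfft}
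With $\tO(B)$ nonadaptive samples and time, one can compute a vector $a$ supported on $\tO(B)$ points of $[-N,N]$ such that $\max_{|m|\le N}|a_m-f_m|\le\mu$ with probability $1-e^{-n}$.
\end{lemma}

\begin{lemma}\label{lem:soft}
Let $B=\lceil100d/\epsilon\rceil$, and let $a$ be as in Lemma~\ref{lem:sfft}. In time $\tO(B)$ one can compute $a'$, supported within the support of $a$, such that every $d$-sparse $b$ supported on $[-N,N]$ satisfies
\[
(1-\epsilon)\|a'-b\|^2\le\|(f_m)_m-b\|^2+Be^{-2n}\|f\|^2 .
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:improper}]
The set $S(Z)$ has size at most $d=O(n^4K)$. It lies in a known range $|j|\le O(n^2)$, $|m|\le N=e^{O(n)}$. For each such $j$, apply both lemmas to $f(t)=\sqrt{L_j}\,(g_ju)(L_jt)$ on $[0,1)$. By Parseval's identity and \eqref{eq:gj}, the sequence $(f_m)_m$ differs from $(\ip u{\psi_{j,m}})_m$ by at most $\sum_{r\ge1}\chi(2\pi r)^n\|u\|=e^{-\Omega(n)}\|u\|$.

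Let $a'$ collect the outputs, and let $b$ be the restriction of $Uv$ to $S(Z)$. Summing Lemma~\ref{lem:soft} over $j$ and using \eqref{eq:sparse}, we get
\[
\|a'-Uv\|\le(1+\epsilon)\|U(u-v)\|+e^{-\Omega(n)}(\|u\|+\|v\|).
\]
Output $u_0=U^*a'$, and let $Z_0$ consist of the points $z_\nu$ with $a'_\nu\ne0$, each with multiplicity $n+1$. The claim follows from $\|U^*U-I\|\le e^{-\Omega(n)}$.
\end{proof}

\subsection{Proofs of Lemma~\ref{lem:sfft} and Lemma~\ref{lem:soft}}
\begin{proof}[Proof of Lemma~\ref{lem:sfft}]
Let $P=CBn^2$ for a large constant $C$, and let $\beta=e^{-2n}/N$. A \emph{trial} picks a random prime $p\in[P,2P]$ and a uniform $\theta\in[0,1)$. Let $I=O(n)$ satisfy $2^I>2N$. For each shift $\theta'=\theta+2^{-i}$ with $0\le i\le I$, it computes by an FFT
\[
Y_c(\theta'):=\frac1p\sum_{r=0}^{p-1}f(\theta'+r/p+\zeta_r)e^{-2\pi\bi cr/p}\qquad(c\in\Z/p\Z).
\]
Here the $\zeta_r$ are independent and uniform on $[-\beta,\beta]$. Averaging over them gives
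\[
\E_\zeta Y_c(\theta')=\sum_{m'\equiv c\ (p)}f_{m'}\frac{\sin2\pi\beta m'}{2\pi\beta m'}e^{2\pi\bi m'\theta'} .
\]
The variance, averaged over $\theta$, is at most $\frac1p\E_\zeta\|f(\cdot+\zeta)-f\|^2=O(\Err^2/P+e^{-4n}\|f\|^2)$.

Fix $|m|\le N$. Frequencies with $|m'|>e^{4n}N$ are damped by a factor $e^{-2n}$. For any other $m'\ne m$, counting prime factors shows $\Pr[p\mid m-m']=O(n/P)$. So with probability $0.99$, no other element of the optimal set $T$ is congruent to $m$, and the remaining such $m'$ carry energy $O(n\Err^2/P)$. For such a prime,
\[
\E\,|Y_m(\theta')-f_me^{2\pi\bi m\theta'}|^2=O(n\Err^2/P+e^{-4n}\|f\|^2)=O(\mu^2/(Cn)).
\]
By Markov's inequality, with probability $0.9$ over the trial, the error is at most $\mu/10$ at all shifts.

Suppose this happens and $|f_m|\ge\mu$. Then the argument of $Y_m(\theta+2^{-i})/Y_m(\theta)$ differs from $2\pi m/2^i$ by less than $\pi/2$. This determines $m\bmod2^i$ from $m\bmod2^{i-1}$, and hence determines $m$. Decode every bucket in this way in $O(n)$ trials, and keep the results that lie in $[-N,N]$. For each of them, let $a_m$ be the median of $Y_m(\theta)e^{-2\pi\bi m\theta}$ over $O(n)$ fresh trials, taken separately for real and imaginary parts. Set the other entries to zero. Chernoff bounds and a union bound over $|m|\le N$ finish the proof.
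\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:soft}]
Let $T_0$ index the $d$ largest entries of $a$. Obtain $a'$ by reducing the modulus of every entry of $a$ by $\lambda$, stopping at zero. Choose $\lambda\ge0$ so that
\[
\|a'_{T_0^c}\|_1=3\lambda d/\epsilon .
\]
By monotonicity there is a unique such $\lambda$, and sorting finds it.

Let $r=(f_m)_m-a'$ and $\Delta=a'-b$. For $|m|\le N$ we have $|r_m|\le\lambda+\mu$ and $\Re(r_m\overline{a'_m})\ge(\lambda-\mu)|a'_m|$. Let $S\subset[-N,N]$ contain the support of $b$. Splitting $\ip r\Delta$ between $S$ and $S^c$ gives
\[
\|(f_m)_m-b\|^2=\|r+\Delta\|^2\ge(1-\epsilon)\|\Delta\|^2+\|r\|^2+2(\lambda-\mu)\|a'_{S^c}\|_1-(\lambda+\mu)^2|S|/\epsilon .
\]
If $\lambda\ge2\mu$, take $S$ to be the support of $b$. Then $\|a'_{S^c}\|_1\ge3\lambda d/\epsilon$, so the last two terms have a nonnegative sum.

If $\lambda<2\mu$, add $T_0$ to $S$. Then $\|a'_{S^c}\|_1\le6\mu d/\epsilon$, so the last two terms sum to at least $-30\mu^2d/\epsilon$. This suffices when $\mu=e^{-n}\|f\|$. Otherwise $\Err=\mu\sqrt B$. The set $T=T_0\cup\{m:|a'_m|\ge\mu\}$ has size at most $B$, and $\|a'_{T^c}\|^2\le6\mu^2d/\epsilon$. Hence $\|r\|\ge\Err-\mu\sqrt{6d/\epsilon}\ge7\mu\sqrt{d/\epsilon}$, and $\|r\|^2$ covers the loss.
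\end{proof}

\section{Nearly Proper Learning}\label{sec:proper}
The multiset $Z_0$ of Theorem~\ref{thm:improper} is small, but its cost may be huge. We now reduce the cost without taking more samples.

\begin{theorem}\label{thm:compress}
Given $K\le(nk/\epsilon)^{O(1)}$, a tame $Z_0$, and $u_0\in V_{Z_0}$, Algorithm~\ref{alg:compress} runs in time $\tO(|Z_0|+K/\epsilon)$. It outputs a tame $W'$ with $\kappa(W')=\tO(K/\epsilon)$ and $\tilde v\in V_{W'}$. For every tame $Z$ with $\kappa(Z)\le K$ and every $v\in V_Z$,
\[
\|\tilde v-v\|\le(1+O(\epsilon))\|u_0-v\|+e^{-\Omega(n)}\|v\|.
\]
\end{theorem}

\begin{lemma}\label{lem:convert}
Given a tame $W$ and $v\in V_W$, one can compute in time $\tO(\kappa(W))$ an $\tO(\kappa(W))$-Fourier-sparse signal that is within $e^{-\Omega(n)}\|v\|$ of $wv$ in $L_2[0,2]$. Its frequencies have size $e^{O(n)}$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
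For a function $f$ on $[0,2]$, write $f^+(s)=f(s)$ and $f^-(s)=f(2-s)$. Both $x^\pm$ are $k$-Fourier-sparse. Let $v^\pm$ approximate $wx^\pm$ as in Theorem~\ref{thm:structure}. Apply Theorem~\ref{thm:improper} and then Theorem~\ref{thm:compress} to $u=wy^\pm$, with $K=O(n^6k)$. We obtain $\tilde v^\pm$ of cost $\tO(k/\epsilon)$ with
\[
\|\tilde v^\pm-wx^\pm\|\le(1+O(\epsilon))\|w\eta^\pm\|+e^{-\Omega(n)}\|x\| .
\]
Put $x^\sharp(s)=w(s)\tilde v^+(s)+w(2-s)\tilde v^-(2-s)$ on $[0,2]$. By \eqref{eq:window} and pointwise Cauchy--Schwarz,
\[
\|x^\sharp-x\|^2\le\|\tilde v^+-wx^+\|^2+\|\tilde v^--wx^-\|^2 .
\]
Also $\|w\eta^+\|^2+\|w\eta^-\|^2=\|\eta\|^2$. Hence $\|x^\sharp-x\|\le(1+O(\epsilon))\|\eta\|+e^{-\Omega(n)}\|x\|$. Apply Lemma~\ref{lem:convert} to $\tilde v^+$ and $\tilde v^-$ to get $\tilde x$. This adds an error $e^{-\Omega(n)}(\|x\|+\|\eta\|)$.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:compress} and Lemma~\ref{lem:convert}}
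Choose $K'=O(n^6K)$ so that the right side of \eqref{eq:weighted} is at most $\sqrt{K'}\|v\|$ whenever $\kappa(Z)\le K$.

\begin{algorithm}[h]
\caption{Reducing the cost}\label{alg:compress}
\begin{algorithmic}[1]
\State $S_0\gets S(Z_0)$ and $W\gets\emptyset$
\For{$t=0,1,\ldots,n-1$}
\State $c_\nu\gets\ip{u_t}{\psi_\nu}$ for $\nu\in S_0$, and $\sigma^2\gets\sum_{\nu\in S_0}|c_\nu|^2$
\State $H\gets\{\nu\in S_0:|c_\nu|^2>\epsilon\sigma^2\kappa(z_\nu)/(16K')\}$ and $h\gets\sum_{\nu\in H}c_\nu\psi_\nu$
\State $W_t\gets\{z_\nu:\nu\in H\}$, each point with multiplicity $n+1$
\If{$\sum_{\nu\in H}|c_\nu|^2\le\sigma^2/2$} \Return $W'=W\cup W_t$ and $\tilde v=u_0-M_W(u_t-h)$\label{line:stop}
\EndIf
\State $u_{t+1}\gets T_{W_t}u_t$ and $W\gets W\cup W_t$
\EndFor
\State \Return $W'=W$ and $\tilde v=u_0-M_Wu_n$\label{line:end}
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:compress}]
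By Fact~\ref{fact:model}, $u_t=T_Wu_0\in V_{Z_0}$ in every round. So $\sigma=(1\pm e^{-\Omega(n)})\|u_t\|$ by Theorem~\ref{thm:frame}. The definition of $H$ gives $\sum_{\nu\in H}\kappa(z_\nu)\le16K'/\epsilon$, and thus $\kappa(W')=\tO(K/\epsilon)$.

We store every function through its rational transform. The numbers $c_\nu$ are known multiples of $\wh u_t^{(n)}(\bar z_\nu)$. We get them by reducing the numerator and denominator modulo all $(z-\bar z_\nu)^{n+1}$. The update is one modular computation, by Fact~\ref{fact:model}, and a gcd puts the output in lowest terms. This proves the time bound.

If round $t$ does not return, then $\sigma^2/2<\sum_H|c_\nu|^2\le(1+e^{-\Omega(n)})\|P_{W_t}u_t\|^2$, because $\psi_\nu\in V_{W_t}$ for $\nu\in H$. Hence $\|u_{t+1}\|^2\le0.6\|u_t\|^2$.

Consider the moment of return, with $t=n$ and $h=0$ in line~\ref{line:end}. Let $\eta_0=u_0-v$, $\eta_t=T_W\eta_0$, and $v_t=T_Wv$. Then $v_t\in V_Z$. We have $\tilde v=P_Wu_0+M_Wh\in V_{W'}$ and $\tilde v-v=P_W\eta_0+M_W(h-v_t)$. Therefore
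\[
\|\tilde v-v\|^2=\|P_W\eta_0\|^2+\|h-v_t\|^2,\qquad\|\eta_0\|^2=\|P_W\eta_0\|^2+\|\eta_t\|^2 .
\]
So it suffices to prove
\begin{equation}\label{eq:last}
\|h-v_t\|\le(1+O(\epsilon))\|\eta_t\|+e^{-\Omega(n)}(\|u_0\|+\|v\|).
\end{equation}
In line~\ref{line:end}, this holds because $\|v_n\|\le\|\eta_n\|+\|u_n\|$ and $\|u_n\|\le e^{-\Omega(n)}\|u_0\|$.

In line~\ref{line:stop}, let $c=Uu_t$, and let $r=c-c_H$ be its part outside $H$. Then $\|r\|^2\ge\sigma^2/2$ and $\ip cr=\|r\|^2$. Apply \eqref{eq:weighted} to $v_t$ on $S_0\setminus H$, and \eqref{eq:sparse} to $u_t$ outside $S_0$:
\[
|\ip{Uv_t}r|\le\Big(\frac{\sqrt\epsilon}4+e^{-\Omega(n)}\Big)\sigma\|v_t\|\le\frac{\sqrt\epsilon}3\sigma(\|\eta_t\|+2\sigma).
\]
Since $c_H-Uv_t=U\eta_t-r$ and $\epsilon\le1/100$,
\begin{align*}
\|c_H-Uv_t\|^2&=\|U\eta_t\|^2-\|r\|^2+2\Re\ip{Uv_t}r\\
&\le\|U\eta_t\|^2-\frac{\sigma^2}4+\frac23\sqrt\epsilon\,\sigma\|\eta_t\|\le\|U\eta_t\|^2+\epsilon\|\eta_t\|^2 .
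\end{align*}
As $h=U^*c_H$ and $\|U^*U-I\|\le e^{-\Omega(n)}$, this proves \eqref{eq:last}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:convert}]
Take $\mathcal B$ and $\Gamma$ from Lemma~\ref{lem:contour}. Split $\Gamma$ into segments, with $O(1)$ segments of length at most $\ell_Q/4$ in each $Q\in\mathcal B$. On the disc of radius $\ell_Q/4$ about the midpoint of a segment, $\wh v(z)e^{\bi zs}$ is analytic and $O(\|v\|/\sqrt{\ell_Q})$, uniformly in $s\ge0$. Apply the $M$-point Clenshaw--Curtis rule, which has positive weights and is exact in degree less than $M$ \cite{Tre13}. By Taylor's theorem its error is $O(2^{-M}\sqrt{\ell_Q}\|v\|)$.

With $M=O(n)$, one multipoint evaluation of $\wh v$ therefore gives a sum $\sum_ic_ie_{z_i}$ that is uniformly within $e^{-n}\|v\|$ of $v$. It has $\sum_i\kappa(z_i)=\tO(\kappa(W))$ and $\sum_i|c_i|\le e^{O(n)}\|v\|$.

Replace $w$ by $q$. By Lemma~\ref{lem:poly}, replace each $q(s)e^{-s\Im z_i}$ by a polynomial $p_i$ of degree $d_i=O(n^2\kappa(z_i))$, with error $e^{-Cn}$ for a large constant $C$. Finally, replace $p_i(s)$ by $p_i((e^{\bi\tau s}-1)/(\bi\tau))$. This moves the argument by at most $2\tau$. So the inequalities of Markov and Bernstein bound the change by $O(d_i^2\tau)$, which is below $e^{-Cn}$ for a suitable $\tau=e^{-O(n)}$. The $i$th term now has the $d_i+1$ real frequencies $\Re z_i+\tau r$, $0\le r\le d_i$. A Taylor shift computes its amplitudes.
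\end{proof}

\section{Frequency Recovery}\label{sec:cover}
We prove Theorem~\ref{thm:cover}. For the upper bound we use one external result.

\begin{lemma}[{\cite[Lemma 6.1]{CCSW26b}}]\label{lem:orth}
There is a constant $C$ with the following property. Let $0<\theta\le1/2$, and let $x_1,x_2$ be $a$- and $b$-Fourier-sparse. If their frequency sets are at distance more than $C\frac{ab}\theta\log\frac{ab}\theta$, then $|\ip{x_1}{x_2}|\le\theta\|x_1\|\|x_2\|$ on the window.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:cover}(1)]
Run Theorem~\ref{thm:main} with $\epsilon=1/2$ and $\delta=\sqrt\gamma/100$. Let $K=\tO(k)$, $K\ge2$, bound the total number of frequencies of $x$ and $\tilde x$. Put $D=C_2n^2K$ for a large constant $C_2$.

We cluster frequencies by the rule of \cite{CCSW26b}. Start from singletons. While two clusters $A,A'$ are within distance $D\min\{|A|,|A'|\}$, merge them together with everything between them. By induction, a cluster $A$ has diameter at most $D|A|\log_2|A|$. When the process stops, any signals $z_A$ with frequencies in the respective clusters satisfy
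\begin{equation}\label{eq:riesz}
\tfrac12\sum_A\|z_A\|^2\le\Big\|\sum_Az_A\Big\|^2\le\tfrac32\sum_A\|z_A\|^2 .
\end{equation}
To see this, let $\theta_{AA'}=C_1n|A||A'|/\mathrm{dist}(A,A')$ for $A\ne A'$, with a large constant $C_1$. Fix $A$, and consider the clusters on one side of it with size in $[2^i,2^{i+1})$ and at most $|A|$. The $r$th of them is at distance at least $rD2^i$ from $A$. Hence $\sum\theta_{AA'}^2=O(n^3K^2/D^2)\le1/4$. All distances are $e^{O(n)}$, so Lemma~\ref{lem:orth} applies with $\theta=\theta_{AA'}$. This proves \eqref{eq:riesz}.

The algorithm clusters the frequencies of $\tilde x$, which takes time $\tO(K)$ with a priority queue. For each cluster $A$, it computes the energy $m_A$ of the corresponding part of $\tilde x$. This takes $O(1)$ products of a Cauchy matrix with a vector, in time $\tO(|A|)$ \cite{Ger88}. Let
\[
\tau=\frac{c\gamma\sum_Am_A}{DK\log_2K},\qquad r_i=2^iD\log_2K\quad(0\le i\le\lceil\log_2K\rceil),
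\]
for a small constant $c$. (If $\tilde x=0$, output $J=\emptyset$.) Keep each interval $[ar_i,(a+2)r_i]$, $a\in\Z$, for which the clusters inside it have total energy at least $\tau r_i$. Let $J$ be the union of the kept intervals. For each $i$ there are $O(K)$ of them, of total length $O(\min\{Kr_i,\sum_Am_A/\tau\})$. So $|J|=\tO(k^2\min\{k,1/\gamma\})$.

For the analysis, add the frequencies of $x$. A new frequency inside the range of a cluster joins it, and the others become singletons. Then resume merging. The final clusters $E$ obey the same diameter bound and \eqref{eq:riesz}, and each earlier cluster lies in one of them. Write $x_E,\tilde x_E$ for the parts of $x,\tilde x$ in $E$. Each $E$ lies in one of the candidate intervals with $r_i\le2D|E|\log_2K$. If $E\not\subset J$, that interval was not kept, so $\|\tilde x_E\|^2\le3\tau D|E|\log_2K$. By \eqref{eq:riesz},
\[
\Big\|\sum_{E\not\subset J}x_E\Big\|^2\le3\sum_E\|x_E-\tilde x_E\|^2+3\sum_{E\not\subset J}\|\tilde x_E\|^2\le6\|x-\tilde x\|^2+18c\gamma\|\tilde x\|^2 .
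\]
This is at most $O(\|\eta\|^2)+\gamma\|x\|^2$ when $c$ is small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}(2)]
Let $p=\lfloor\min\{k/4,1/(1000\gamma)\}\rfloor$, $\xi_l=lk^4$, and $y=\sum_{l=1}^pe^{\bi\xi_ls}$. Let $D=ck^2/\log^2k$ for a small constant $c$. Fix $l\le p$ and $\zeta\in[\xi_l+D/2,\xi_l+D]$. We show that $\Pr[\zeta\in J]\ge0.9$ on the observation $y$. Integrating over $\zeta$ and summing over $l$ then gives $\E|J|=\Omega(pD)$.

The layer $b(s)=\sqrt De^{-Ds+\bi\xi_ls}$ has $\|b\|\ge0.7$. By Lemma~\ref{lem:poly}, it is within $1/k$ of both $e^{\bi\xi_ls}p_1(s)$ and $e^{\bi\zeta s}p_2(s)$, for polynomials of degree exactly $d=\lfloor k/4\rfloor$. Put $X=(e^{\bi\tau s}-1)/(\bi\tau)$ and
\[
x=\sum_{l'\ne l}e^{\bi\xi_{l'}s}+e^{\bi\xi_ls}(1+p_1(X))-e^{\bi\zeta s}p_2(X).
\]
For small $\tau$, this signal is $k$-Fourier-sparse, $\|x-y\|\le3/k$, and $\|x\|^2\le3p$. So the terms that a cover discards must sum to a function of norm at most $0.1$.

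The last two summands are two groups of $d+1$ terms. We claim that, for small $\tau$, each group is discarded entirely or not at all. A group is an exponential times $\sum_{j=0}^da_j(1+\bi\tau X)^j$, where every $|a_j|=\Theta(\tau^{-d})$ as $\tau\to0$. Let $A$ be a nonempty proper subset of $\{0,\ldots,d\}$. The coefficient of $X^r$ in the sum over $A$ is $(\bi\tau)^r\sum_{j\in A}a_j\binom jr$. The matrix $\big(\binom jr\big)_{j\in A,\,r<|A|}$ is invertible, so one of these coefficients is $\Omega(1/\tau)$. As $\tau\to0$, the functions $X^re^{\bi\xi_ls}$ and $X^re^{\bi\zeta s}$ with $r\le d$, together with the other tones, converge to a linearly independent family. Hence the discarded sum would have unbounded norm, which proves the claim.

Suppose the group at $\zeta$ is discarded. Then the discarded sum is within $3/k$ of $-b$ or of $e^{\bi\xi_ls}$, plus some tones with $l'\ne l$. Those tones have inner products $O(k^{-3})$ with both functions and with each other. So the norm is at least $1/2$, a contradiction. Thus this group is kept, and $\zeta\in J$.
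\end{proof}

\section{Lower Bounds}\label{sec:lower}
We return to the window $[-1,1]$. Notation in this section is local to each proof.

\subsection{Proof of Theorem~\ref{thm:samples}}
Normalize the norm so that tones are unit vectors. Let $\gamma=20\epsilon\le1/4$ and $N=\lfloor F/k\rfloor$. Pick $f_j$ uniformly from $\{(j-1)N+1,\ldots,jN\}$, independently for $j\le k$. Put $z=k^{-1/2}\sum_je^{2\pi\bi f_jt}$ and $x=z/\gamma$. Split the window into $M$ equal cells. On each cell, let $y$ be constant, equal to the value of $z$ at the midpoint plus an independent complex Gaussian of variance $1/\gamma$.

As $M\to\infty$, $\|\eta\|^2$ tends in probability to $(1/\gamma-1)^2+1/\gamma\le\gamma^{-2}(1-3\gamma/4)$. So for large $M$, the guarantee gives $\|\gamma\tilde x-z\|\le1-\gamma/4$ with probability at least $0.8$. In that case $u=\tilde x/\|\tilde x\|$ has $|\ip uz|\ge\sqrt\gamma/2$. (Set $u=0$ if $\tilde x=0$.) Hence $\E|\ip uz|\ge0.4\sqrt\gamma$.

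Suppose the algorithm takes $m$ samples. Fix $j$ and the other frequencies, and let $\E_0$ refer to the run in which tone $j$ is removed from $y$. In that run $u$ does not depend on $f_j$. So Bessel's inequality gives $\E_0|\ip u{e^{2\pi\bi f_jt}}|^2\le1/N$, on average over $f_j$. For each $f_j$, every newly queried cell multiplies the second moment of the likelihood ratio by $e^{2\gamma/k}$, whatever the history. By Cauchy--Schwarz, $\E|\ip u{e^{2\pi\bi f_jt}}|\le e^{m\gamma/k}/\sqrt N$. Summing over $j$ gives $0.4\sqrt\gamma\le\sqrt{k/N}\,e^{m\gamma/k}$, and so $m\ge\frac k{40\epsilon}\ln\frac{\epsilon F}{k^2}$.\qed

\subsection{Proof of Theorem~\ref{thm:hard}}
\begin{lemma}\label{lem:pencil}
Let $a,b\in\R$, and let $E$ be analytic on $|Y|\le5$. If $a(Y-1)^3+b(Y+1)^3+E(Y)$ has only real zeros in this disc, then $\min\{|a|,|b|\}\le3\max|E|$.
\end{lemma}
\begin{proof}
By symmetry assume $0<|b|\le|a|$, and write $b=-as^3$ with $s\in[-1,1]$. Substitute $W=(Y-1)/(Y+1)$. The disc $|W-se^{2\pi\bi/3}|\le|s|/2$ contains no real point. On it $|W|\le3/2$ and $|W-1|\ge1/2$, so $|Y|\le5$ and $|Y+1|\ge4/5$. On its boundary $|aW^3+b|\ge\frac34|b|$, while $|E/(Y+1)^3|\le2\max|E|$. If $|b|>3\max|E|$, Rouch\'e's theorem gives a nonreal zero.
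\end{proof}

\paragraph{The construction.} Take an instance of Subset Sum with positive integers $u_1,\ldots,u_{N-1}$ and target $T\ge1$. Put $u_N=-(T+\sum_{l<N}u_l)$. The instance is solvable exactly when there are $w_l\in\{u_l,2u_l\}$ with $\sum_{l\le N}w_l=0$, since the choice $w_N=2u_N$ never gives sum zero.

We choose small positive rationals $\beta$, $\rho$, $\tau$ of polynomial bit length, in this order. The letter $M$ denotes bounds of the form $2^{\poly(\text{input length})}$ that do not depend on these three numbers. The letter $M'$ denotes such bounds that may depend on $\beta$ and $\rho$. Define
\[
P_\pm(Y)=(Y\mp1)^3-\beta^2(Y\mp1),\qquad q=2P_--P_+,\qquad G=2(P_+-P_-)/q .
\]
The monic cubic $q$ is close to $Y^3+9Y^2+3Y+3$, so its roots lie in $|Y|<10$. It is coprime to $P_+-P_-$, and $G=O(1/|Y|)$ at infinity. Let $\Pi(X)=\prod_{l=1}^N(X-l)$, and define polynomials $Q$ and $A$ by
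\[
Q(X)=\prod_{l=1}^Nq\Big(\frac{X-l}\rho\Big),\qquad\frac{A(X)}{Q(X)}=\sum_{l=1}^N\Pi'(l)\,u_l\,G\Big(\frac{X-l}\rho\Big).
\]
They are coprime. Let $k=4N-2$ and $R=k+3N-2$. For a polynomial $H$, let $\mu(H)$ be the coefficient of $X^{3N-1}$ in $HA^{-1}\bmod Q$. A real polynomial $P$ of degree at most $k$ satisfies
\begin{equation}\label{eq:apolar}
\mu(X^rP)=0\qquad(0\le r\le R-k)
\end{equation}
exactly when $PA^{-1}\bmod Q$ is constant. This means $P=cA+QB$ with $c\in\R$ and $\deg B\le N-2$. The instance of our problem is
\[
y(t)=\sum_{r=0}^R\mu(X^r)\frac{(\bi\tau t)^r}{r!},\qquad\sigma=M'\tau^{R+1}.
\]

For $P=cA+QB$, put $w_l=B(l)/\Pi'(l)$ and $\nu=\max\{|c|,|w_1|,\ldots,|w_N|\}$. Then $B=\Pi\sum_lw_l/(X-l)$, and the degree bound on $B$ is equivalent to $\sum_lw_l=0$. For $|Y|\le10$,
\begin{equation}\label{eq:local}
\Phi_l(Y):=\frac{q(Y)P(l+\rho Y)}{\Pi'(l)Q(l+\rho Y)}=(2cu_l-w_l)P_+(Y)+2(w_l-cu_l)P_-(Y)+O(\rho M\nu).
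\end{equation}
On this disc, $\Phi_l$ is $P(l+\rho Y)$ times an analytic function without zeros. We take $\beta$ so that $\beta^2MN\max|u_l|$ is a small constant, and then $\rho$ so that $\rho M/\beta^3$ is a small constant.

\paragraph{Solvable instances.} Take $c=1$ and a solution $(w_l)$. Then $\Phi_l=w_lP_\pm+O(\rho M)$ for one of the two signs. The roots of $P_\pm$ are simple and $\beta$ apart, so $\Phi_l$ changes sign three times near them. At $X=l\pm10\rho$, the sign of $P/Q$ is that of $w_l\Pi'(l)$, and this alternates for $l<N$. So $P$ has $N-2$ further roots. In total it has $k$ distinct roots, all in $[0,N+1]$.

Let $\mathcal I$ denote interpolation at these roots, and put $x(t)=\mu(\mathcal I[e^{\bi\tau tX}])$. This signal is $k$-Fourier-sparse, with frequencies in $[-1,1]$ for small $\tau$. Let $S(X)$ be the Taylor polynomial of $e^{\bi\tau tX}$ of degree $R$. By \eqref{eq:apolar}, $y(t)=\mu(S)=\mu(\mathcal I[S])$. The derivatives of $e^{\bi\tau tX}-S$ of order less than $k$ are at most $M\tau^{R+1}$ on $[0,N+1]$. So Newton's interpolation formula gives $\|x-y\|\le M'\tau^{R+1}$. This bound defines $\sigma$.

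\paragraph{A close signal gives a solution.} Suppose $x=\sum_j\alpha_je^{\bi\lambda_jt}$ is $k$-Fourier-sparse and $\|x-y\|\le2^k\sigma$. Let $P_0$ be $\prod_j(X-\lambda_j/\tau)$, scaled so that its largest coefficient has modulus $1$. With $\partial=(\bi\tau)^{-1}d/dt$, we have $P_0(\partial)x=0$. Also $\partial^py=\mu(X^p)+O(\tau M')$ on the window for $p\le R$. Let $\varphi$ be the multiple of $(1-t^2)^R$ with integral $1$. For $r\le R-k$, integration by parts gives
\[
|\mu(X^rP_0)|\le\tau M'+\Big|\int_{-1}^1\varphi\,\partial^rP_0(\partial)(y-x)\Big|\le\tau M'+M'\tau^{-R}\|y-x\|\le\tau M' .
\]
The system \eqref{eq:apolar} has rational coefficients of polynomial bit length. So $P_0$ is within $\tau M'$ of an exact solution $P=cA+QB$, and $\nu\ge1/M'$.

For small $\tau$, \eqref{eq:local} therefore also holds with $P_0$ in place of $P$ on the left side. Since $P_0$ has only real roots, Lemma~\ref{lem:pencil} gives, for every $l$,
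\[
\min\{|w_l-cu_l|,|w_l-2cu_l|\}=O((\rho+\beta^2)M\nu)\le\frac\nu{100N\max_l|u_l|}.
\]
This forces $\nu\le3|c|\max_l|u_l|$. So $c\ne0$, and each $w_l/c$ is within $1/(30N)$ of $u_l$ or $2u_l$. As $\sum_lw_l=0$, these integers sum to zero. The instance is solvable.

\paragraph{Learners.} Run a learner on $y$ with $\delta=\sigma/M'$, so that $\delta\|x\|\le\sigma$ in the solvable case. Its output then satisfies $\|\tilde x-y\|\le(2^{k-2}+2)\sigma\le\frac34\cdot2^k\sigma$. In the unsolvable case, every output has $\|\tilde x-y\|>2^k\sigma$. The distance can be approximated to the required precision in polynomial time, so Subset Sum is in RP.\qed

\begin{remark}
By apolarity \cite{Ble15}, the binary form $\sum_r\binom Rr\mu(X^r)X^rY^{R-r}$ has real Waring rank at most $k$ exactly when \eqref{eq:apolar} has a solution with $k$ distinct real projective roots. So the proof also shows that computing the real Waring rank of a binary form with rational coefficients is NP-hard.
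\end{remark}

\appendix
\section{Related Work}\label{sec:related}
\paragraph{Fourier-sparse signals.} The plan of passing to a fixed multiscale system and running a sparse Fourier transform at each scale is from \cite{CCSW26b}. So are the clustering rule and the idea of widening a cover in proportion to energy. Post-processing an improper estimate to reduce its sparsity appears in \cite{LLM22}, which also conjectures that hardness sets in when the number of components is not relaxed. The boundary layers in our covering lower bound extend the indistinguishable pair of Chen and Price \cite{CP19}. Lemma~\ref{lem:resolvent} is in the tradition of Hal\'asz's polynomial and of the inequalities of Erd\'elyi \cite{Erd17}. Zhang \cite{Zha26} uses related notch filters to prove the extrapolation bound behind Lemma~\ref{lem:orth}.

\paragraph{Harmonic analysis.} The formula in Lemma~\ref{lem:fokas} has the shape of the unified transform of Fokas \cite{Fok97}. Lemma~\ref{lem:contour} is a simple version of Carleson's contour construction \cite{Gar07}. The $\psi_\nu$ are Cauchy wavelets, viewed on the Fourier side. Greedy approximation that deflates by Blaschke products is known as adaptive Fourier decomposition \cite{QW11} and is closely related to phase unwinding \cite{CoP17}. Algorithm~\ref{alg:compress} adds costs, batches, and a stopping rule for noise.

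\paragraph{Sparse recovery.} Lemma~\ref{lem:sfft} combines standard techniques: aliasing modulo primes \cite{Iwe10} and location from phases \cite{GMS05,HIKP12}. Soft thresholding is classical \cite{Don95}. Lower bounds of order $k/\epsilon$ from Gaussian noise appear in \cite{PW11} for a different recovery guarantee.

\end{document}
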